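\documentclass{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[hidelinks]{hyperref}

\DeclareMathOperator{\acl}{acl}
\DeclareMathOperator{\tp}{tp}
\DeclareMathOperator{\dm}{d}
\def\Ind#1#2{#1\setbox0=\hbox{$#1x$}\kern\wd0\hbox to 0pt{\hss$#1\mid$\hss}
\lower.9\ht0\hbox to 0pt{\hss$#1\smile$\hss}\kern\wd0}
\def\ind{\mathop{\mathpalette\Ind{}}\nolimits}
\def\strong{\leqslant}
\newcommand{\eq}{\mathrm{eq}}

\newtheorem{lemma}{Lemma}[subsection]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem{prop}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{fact}[lemma]{Fact}
\newtheorem{observation}[lemma]{Observation}
\newtheorem{notation}[lemma]{Notation}

\title{The least non-locally modular pregeometry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that Hrushovski's counterexample to Zilber's conjecture is present in every strongly minimal set $D$ that is not locally modular. His non-collapsed construction is a limit of hypergraphs definable on a finite-to-one image of $D$, and a finite localization of $D$ contains the generic flat pregeometry, with intersections of closed sets preserved. Each property characterizes the failure of local modularity, and the flat pregeometries are exactly the countable ones that occur in this way in every such $D$.

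We also show that fusion is a least upper bound: $D$ realizes all finite configurations of a fusion if and only if it realizes those of both factors.
\end{abstract}
\maketitle

\section{Introduction}

By cutting with generic hypersurfaces, we find Hrushovski's counterexample to Zilber's conjecture inside an arbitrary non-locally modular strongly minimal set. It appears twice, as a limit of definable hypergraphs and as a subgeometry. This gives a dichotomy that holds for all strongly minimal sets, and identifies the flat geometry as the least one that is not locally modular. Finally, we show that Hrushovski's other construction, fusion, has a universal property as well.

Few things are known to hold of all non-locally modular strongly minimal sets. The classical ones are that such a set interprets a pseudoplane and is not locally finite, due to Zilber, and that it has arbitrarily large families of plane curves, due to Hrushovski (see \cite{Pil96}). Zilber expected these sets to have one object in common, an algebraically closed field. They do have an object in common, and it is the one that was built to refute him.

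\medskip
Algebraic closure makes a strongly minimal set into a pregeometry. The set is \emph{locally modular} if its closed sets obey the modular law once a non-algebraic point is named. Hrushovski disproved Zilber's conjecture by building from a hypergraph a non-locally modular example with no infinite group \cite{Hru93}, and again by fusing two strongly minimal sets into one \cite{Hru92}. It has been asked since what place these examples should have in a general theory \cite{Has08,HM13}. Evans and Ferreira \cite{EF11,EF12} determined the pregeometries arising from the first construction. Mermelstein \cite{Mer20} presented them as generic structures sharing an $\omega$-stable theory, with a view to reviving the classification program. Those papers study the examples from within. We start instead from a strongly minimal set about which nothing is known.

To state the results we recall the construction. For a finite set $A$ of vertices in a hypergraph, $\delta(A)$ is $|A|$ minus the number of edges contained in $A$, and $\dm(A)$ is the least value of $\delta$ on a finite superset of $A$. If $\delta$ is non-negative, then $\dm$ is the dimension function of a pregeometry. The pregeometries obtained in this way are exactly those that are \emph{flat} in Hrushovski's sense \cite{Mer20}. For a set $I$ of permitted edge sizes there is a generic such hypergraph $\mathcal{M}_I$, the \emph{non-collapsed construction}. When all sizes are permitted, its pregeometry is the \emph{generic flat pregeometry} $\mathcal{G}$. Following \cite{Mer20}, for pregeometries $H\subseteq G$ we write $H\sqsubseteq^* G$ if the intersection of any two closed sets of $H$ spans the intersection of their closures in $G$.

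Let $D$ be a saturated strongly minimal set that is not locally modular. We prove the following.
\begin{enumerate}
\item There is a definable finite-to-one surjection $D\to X$ such that, for every $I$, the structure $\mathcal{M}_I$ is elementarily equivalent to an ultraproduct of definable hypergraphs on $X$ (Theorem \ref{thm: limit}).
\item There is a finite $P\subseteq D$ such that every countable flat pregeometry, in particular $\mathcal{G}$, is $\sqsubseteq^*$-embedded in the localization of $D$ at $P$ (Theorem \ref{thm: flat}).
\item The finite configurations of a fusion of $D_1$ and $D_2$ are all realized in $D$ if and only if those of $D_1$ and $D_2$ are (Theorem \ref{thm: fusion}).
\end{enumerate}
Both (1) and (2) fail for every locally modular $D$, and no countable pregeometry other than a flat one is $\sqsubseteq^*$-embedded in a localization of every non-locally modular $D$. The limit in (1) cannot be replaced by a single hypergraph, since $\mathcal{M}_{\{3\}}$ has infinite Morley rank. Statement (3) gives a precise form to Hrushovski's suggestion in \cite{Hru92} that the geometry of a fusion is flat over those of its factors. It concerns finite configurations, and does not classify these geometries up to isomorphism.

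\smallskip
In the first part of the paper we build a substitute for hypersurfaces of high degree: families of subsets of $X^r$ on which any $k$ distinct points impose independent conditions. For $r=k=2$ this is the very ampleness of Castle and Hasson \cite{CH22}, who adapted the notion from Zariski geometries \cite{HZ96}. We need all $r$ and $k$, and prove what we need directly. The step from $k-1$ points to $k$ points is modelled on Dedekind's lemma on independence of characters. The dimension count in that step is the one used to obtain common information and Ingleton's inequality from a tensor product with the matroid $U_{2,3}$; see \cite{LV81,BGILMS,BGILPS}. We then show that a generic member of such a family cuts down dimension as expected and creates no new intersections of closed sets. No topology, dimension theorem or definability of multiplicity is assumed.

In the second part we deduce (1)--(3). The closest earlier results concern fields. Chapuis, Hrushovski, Koiran and Poizat \cite{CHKP02} identified the limit theory of generic plane curves in characteristic zero as a Hrushovski construction, and Koiran \cite{Koi05} did the same for generic polynomials. They keep the field in the language, whereas (1) concerns the hypergraph alone, over any $D$. That finite flat pregeometries (strict gammoids, see \cite{Eva11}) are linear over large fields goes back to Piff and Welsh \cite{PW70} and Mason \cite{Mas72}. Linear representations do not preserve intersections, and preserving them is the main difficulty in (2) and (3).

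\section{Interpolation}

\subsection{Dimension and meets}

Throughout, $D$ is a sufficiently saturated and homogeneous strongly minimal structure. We work in $D^{\eq}$, and parameter sets are small. We write $\dim$ for Morley rank, which is finite, additive and definable in families, and $\ind$ for independence. A tuple $t\in D^\tau$ is \emph{generic} over $P$ if $\dim(t/P)=\tau$. Any two such tuples are conjugate over $P$. Inclusions and intersections of subtuples of a given tuple refer to their sets of indices.

\begin{fact}[see {\cite[Chapters 1 and 2]{Pil96}}]
\label{fact: basics}
\leavevmode
\begin{enumerate}
\item An infinite algebraically closed subset of $D$ is a model. Over a model $M$, types are stationary and every imaginary is interalgebraic with a real tuple. If $t\ind_M u$, then $\tp(t/Mu)$ is finitely satisfiable in $M$.
\item A stationary type has a canonical base in $D^{\eq}$. Consequently, if $w\ind_A B$ and $w\ind_B A$, then $w$ is independent from $AB$ over $\acl(A)\cap\acl(B)$.
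\item $D$ is locally modular if and only if every stationary rank one type in $D^2$ has a canonical base of dimension at most one. In that case any two sets are independent over the intersection of their algebraic closures.
\item (Zilber) If every finite subset of $D$ has finite closure in $D$, then $D$ is locally modular.
\end{enumerate}
\end{fact}

\begin{definition}
Say that $A$ and $B$ \emph{meet in $C$ over $P$} if
\[
\acl(PA)\cap\acl(PB)=\acl(PC).
\]
\end{definition}

\begin{observation}
\label{obs: base change}
Assume $A,B$ meet in $C$ over $P$.
\begin{enumerate}
\item If $w\ind_{PC}AB$, then $A,B$ meet in $C$ over $Pw$.
\item If $A',B'$ meet in $C'$ over $P$ and $AB\ind_P A'B'$, then $AA',BB'$ meet in $CC'$ over $P$.
\end{enumerate}
\end{observation}

\begin{proof}
(1) Let $z\in\acl(PwA)\cap\acl(PwB)$. Then $zw\ind_{PA}B$ and $zw\ind_{PB}A$, so $zw\ind_{PC}AB$ by Fact \ref{fact: basics}(2). Hence $z\in\acl(PCw)$.

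(2) By (1), an element of $\acl(PAA')\cap\acl(PBB')$ lies in $\acl(PCA'B')$ and in $\acl(PC'AB)$. These two sets are independent over $PCC'$.
\end{proof}

\begin{observation}
\label{obs: definability}
Let $(V_s)$ be a $\emptyset$-definable family of sets of dimension at most $d$, and let $f$ be a $\emptyset$-definable map on their union. Then the condition
\[
\text{every $v\in V_s$ with $\dim(v/s)=d$ has $\dim(f(v)/s)\geq j$}
\]
is definable in $s$. Indeed, by additivity it says that the fibres of $f|V_s$ of dimension greater than $d-j$ have a union of dimension less than $d$.
\end{observation}

The next device, which is standard, turns statements about meets into statements about dimension.

\begin{definition}
Let $x$ be a finite tuple with subtuples $A,B$, and let $C=A\cap B$. A \emph{chain over $P$} is a sequence $x_0,\dots,x_N$ of tuples indexed like $x$ such that for $i<N$:
\begin{itemize}
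\item $x_i$ and $x_{i+1}$ agree on $A$ if $i$ is even, and on $B$ if $i$ is odd. Denote this common subtuple by $K_i$.
\item $x_{i+1}\ind_{PK_i}x_0\dots x_i$.
\end{itemize}
The chain is \emph{conjugate} if $x_0=x$ and each $x_{i+1}$ realizes $\tp(x_i/\acl(PK_i))$.
\end{definition}

All terms of a chain share the subtuple $C$. Conjugate chains of every length exist.

\begin{lemma}
\label{lemma: chains}
Let $x_0,\dots,x_N$ be a chain over $P$.
\begin{enumerate}
\item Assume each $x_i$ has dimension at most $n$ over $P$, and its copies of $A,B$ meet in $C$ over $P$. Then $x_0\dots x_p\ind_{PC}x_q\dots x_N$ whenever $q>p+n$.
\item If the chain is conjugate and $x_0\ind_{PC}x_N$, then $A,B$ meet in $C$ over $P$.
\end{enumerate}
\end{lemma}

\begin{proof}
We suppress $P$. For (1), let $w=x_0\dots x_p$. For $i\geq p$ we have $w\ind_{K_i}K_{i+1}$, so $\dim(w/K_{i+1})\geq\dim(w/K_i)$. If equality holds, then also $w\ind_{K_{i+1}}K_i$, and $w\ind_C K_i$ by Fact \ref{fact: basics}(2). Thus $\dim(w/K_i)$ increases strictly until it reaches $\dim(w/C)$. As $\dim(w/C)-\dim(w/K_p)\leq n$, we get $w\ind_C K_{q-1}$. Since $w\ind_{K_{q-1}}x_q\dots x_N$, we are done.

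For (2), let $z\in\acl(A)\cap\acl(B)$. Inductively, $z$ is algebraic over the copies of both $A$ and $B$ in $x_i$, because the conjugation taking $x_i$ to $x_{i+1}$ fixes $z$. So $z\in\acl(x_0)\cap\acl(x_N)=\acl(C)$.
\end{proof}

\subsection{Separating families}

From now on, unless stated otherwise, $D$ is not locally modular.

\begin{lemma}
\label{lemma: circuit}
There are a model $M$, which is the closure of a finite set, and pairs $a,b\in D^2$ that meet in $\emptyset$ over $M$, with $\dim(a/M)=\dim(b/M)=2$ and $\dim(ab/M)=3$.
\end{lemma}

\begin{proof}
Take a stationary rank one type in $D^2$ whose canonical base $c$ has dimension $m\geq 2$, and a Morley sequence $b^1,b^2,\dots$ in it. As long as $c\notin\acl(b^1\dots b^i)$, the next term forks with $c$ over $b^1\dots b^i$. It then has dimension two over $b^1\dots b^i$, and lowers the dimension of $c$ by one. Let $Q=b^1\dots b^{m-2}$ and $b=b^{m-1}$. By Fact \ref{fact: basics}(4), adding to $Q$ finitely many points generic over $Qbc$ and taking the closure gives a model $M$. Let $a\in D^2$ be interalgebraic with $c$ over $M$. The dimensions are as required.

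Suppose $z\in\acl(Ma)\cap\acl(Mb)$ is not in $\acl(M)$. Then $\dim(b/Mz)=1=\dim(b/Mzc)$, so $c\in\acl(Mz)\subseteq\acl(Mb)$. This contradicts $\dim(ab/M)=3$.
\end{proof}

\begin{notation}
We name the elements of $M$ by constants, and fix $a=(a_1,a_2)$ and $b=(b_1,b_2)$. Any three of these four points are independent. Fix a $\emptyset$-definable $\Phi\subseteq D^4$ containing $ab$, in which any three coordinates leave finitely many choices for the remaining one, and such that every point of $\Phi$ whose first three coordinates are independent realizes $\tp(ab)$.
\end{notation}

\begin{observation}
\label{obs: two points}
Assume $uw$ and $u'w$ both realize $\tp(ab)$, or both realize $\tp(ba)$. If $u\ind_w u'$, then $u\ind u'$.
\end{observation}

\begin{proof}
As $\dim(uu'w)=4$, it is enough to see that $w\in\acl(uu')$. Otherwise $\dim(w/uu')=\dim(w/u)=\dim(w/u')=1$. Then $w$ is independent from $u$ over $\acl(u)\cap\acl(u')\subseteq\acl(u)\cap\acl(w)=\acl(\emptyset)$, which is false.
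\end{proof}

\begin{definition}
A \emph{family} on a $\emptyset$-definable set $Y$ is a $\emptyset$-definable $F\subseteq Y\times D^\tau\times D$ all of whose fibres $F(e,t)\subseteq D$ are finite. It \emph{separates} $\bar e=(e_1,\dots,e_j)\in Y^j$ if, for $t$ generic over $\bar e$, the set $\prod_i F(e_i,t)$ is non-empty and each of its members is an independent tuple over $\bar e$. It is \emph{$k$-separating} if it separates every tuple of at most $k$ distinct elements.
\end{definition}

By Observation \ref{obs: definability}, the set of $\bar e\in Y^j$ that $F$ separates is definable. Note also that values which are independent over $\bar e$ remain so over any larger set over which $t$ is generic.

\begin{lemma}
\label{lemma: two separating}
There is a $\emptyset$-definable strongly minimal set $X_0$ that carries a $2$-separating family and contains an element $c$ interalgebraic with $b_1$.
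\end{lemma}

\begin{proof}
Let $a'$ realize $\tp(a/\acl(b))$ with $a'\ind_b a$. Let $\mathbf p$ be the global non-forking extension of $\tp(aa'/\acl(b_1))$, and let $c$ be its canonical base. By Observation \ref{obs: two points} we have $\dim(aa')=4$, while $\dim(aa'/b_1)=3$. So $c$ is not algebraic, and $\acl(c)=\acl(b_1)$. Let $X_0$ be a $\emptyset$-definable strongly minimal set with generic type $\tp(c)$, and let $F$ be a family on $X_0$ such that $F(c,a)$ is the set of conjugates of $b_2$ over $ca$. It separates each single non-algebraic element.

Let $c',c''\in X_0$ be distinct and non-algebraic, let $t$ be generic over $c'c''$, and let $y'\in F(c',t)$ and $y''\in F(c'',t)$. Take automorphisms $\sigma',\sigma''$ sending $cab_2$ to $c'ty'$ and $c''ty''$. Then $\sigma'(b)$ is interalgebraic with $c'y'$, and $\sigma''(b)$ with $c''y''$. We claim that $y',y''$ are independent over $c'c''$.

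If $c'\ind c''$, then $\sigma'(b)\ind_t\sigma''(b)$, and the claim follows from Observation \ref{obs: two points}. Otherwise $\acl(c')=\acl(c'')$. If the claim fails, then $\sigma'(b)$ and $\sigma''(b)$ have the same algebraic closure $K$. Both $\sigma'(a')$ and $\sigma''(a')$ realize the non-forking extension of $\tp(t/K)$ to $Kt$. So $\sigma'(aa')$ and $\sigma''(aa')$ have the same type over $\acl(c')$, that is, $\sigma'(\mathbf p)=\sigma''(\mathbf p)$. As $c$ is the canonical base of $\mathbf p$, this gives $c'=c''$, a contradiction.

Thus every element, and every pair of distinct elements, that $F$ fails to separate involves an algebraic point. By definability and compactness, removing finitely many algebraic points from $X_0$ makes $F$ a $2$-separating family.
\end{proof}

For $1$-separating families $F_1,F_2,F_3$ on $Y$, define a family $[F_1,F_2,F_3]$ on $Y$ by
\[
y\in[F_1,F_2,F_3](e,t_1t_2t_3)\iff \exists y^1y^2y^3\ \Big(\Phi(y^1,y^2,y^3,y)\wedge\bigwedge_{l\leq 3}y^l\in F_l(e,t_l)\Big).
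\]

\begin{lemma}
\label{lemma: Dedekind}
\leavevmode
\begin{enumerate}
\item $[F_1,F_2,F_3]$ separates every tuple that one of the $F_l$ separates.
\item If $k\geq 3$ and $F$ is $(k-1)$-separating, then $[F,F,F]$ is $k$-separating.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\bar e=(e_1,\dots,e_k)$ and let $t_1t_2t_3$ be generic over $\bar e$. Any choice of $y^l_i\in F_l(e_i,t_l)$, for $l\leq 3$, gives three columns that are independent from one another over $\bar e$. Each row is then generic over $\bar e$, and can be completed to a point of $\Phi$. Consider any such completed $k\times 4$ array. Its rows realize $\tp(ab)$. Over any two of the first three columns, the remaining one is entrywise interalgebraic with the fourth. So if one of the first three columns is an independent tuple over $\bar e$, so is the fourth. This proves (1).

For (2), let the $e_i$ be distinct and suppose that the fourth column is dependent over $\bar e$. Then all four columns are. On the other hand, as $F$ is $(k-1)$-separating, any $k-1$ rows are independent from one another over $\bar e$. Hence every entry is algebraic over $\bar e$ and the other entries of its column.

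Write the $i$-th row as $a^ib^i$, and let $P$ consist of $\bar e$ and rows $4,\dots,k$. Over $P$ the first three rows are pairwise independent and have dimension three each. Moreover, each of $a^1,a^2,a^3$ is algebraic over $P$ and the other two, and likewise for $b^1,b^2,b^3$. Let $Z=Pa^2b^3$. Then $\dim(Z/P)=4$ and
\begin{align*}
\dim(a^1Z/P)&=\dim(a^1a^3b^3/P)=5,\\
\dim(b^1Z/P)&=\dim(b^1a^2b^2/P)=5,\\
\dim(a^1b^1Z/P)&=\dim(a^1b^1a^3b^3/P)=6.
\end{align*}
So $\dim(b^1/a^1Z)=\dim(a^1/b^1Z)=1$, which says that $Z\ind_{a^1}b^1$ and $Z\ind_{b^1}a^1$. Since $a^1$ and $b^1$ meet in $\emptyset$, we get $Z\ind a^1b^1$. But $\dim(a^1/Z)=1$.
\end{proof}

\begin{prop}
\label{prop: separating}
There is a $\emptyset$-definable finite-to-one surjection $\pi:D\to X$ such that $X^r$ carries a $k$-separating family for all $r,k\geq 1$.
\end{prop}

\begin{proof}
Applying the family of Lemma \ref{lemma: two separating} to the $i$-th coordinate gives a $1$-separating family on $X_0^n$ that separates any two points differing in that coordinate. By Lemma \ref{lemma: Dedekind}(1) these combine into a $2$-separating family. By Lemma \ref{lemma: Dedekind}(2), $X_0^n$ carries a $k$-separating family for every $k$.

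Let $m$ be the number of conjugates of $c$ over $b_1$. By compactness there is a $\emptyset$-definable finite-to-one map $\pi$, from a cofinite subset of $D$ to the $m$-element subsets of $X_0$, that sends $b_1$ to this set of conjugates. Let $X$ be its image, and send the remaining points of $D$ to one $\emptyset$-definable point of $X$.

Each $e\in X^r$ has finitely many enumerations $\tilde e\in X_0^{mr}$, all interalgebraic with $e$, and an enumeration determines $e$. So if $F$ is $k$-separating on $X_0^{mr}$, then $\bigcup_{\tilde e}F(\tilde e,t)$ defines a $k$-separating family on $X^r$.
\end{proof}

We fix $\pi$ and the strongly minimal set $X$ for the rest of the paper.

\subsection{Interpolating families}

Separation says nothing when $t$ depends on $\bar e$. The next notion has no exceptions.

\begin{definition}
A $\emptyset$-definable collection $(H_t)_{t\in D^\tau}$ of subsets of $X^r$ is a \emph{$k$-interpolating family} if for all $j\leq k$ and all distinct $e_1,\dots,e_j\in X^r$,
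\[
\dim\{t: e_1,\dots,e_j\in H_t\}\leq\tau-j,
\]
with equality when $j=1$.
\end{definition}

\begin{prop}
\label{prop: interpolation}
For all $r$ and $k$ there is a $k$-interpolating family in $X^r$.
\end{prop}

\begin{proof}
Call a tuple a circuit if it is dependent and all its proper subtuples are independent. The tuple $ab$ is a circuit in $D^4$. Given a circuit with last entry $y$, replace $y$ by a triple $u$ such that $uy$ realizes $\tp(ab)$ and $u$ is independent from the circuit over $y$. The result is a circuit with two more entries. So there is a circuit $\bar y\in D^m$ with $m\geq k$. Let $S\subseteq D^m$ be a $\emptyset$-definable set containing $\bar y$, in which any $m-1$ coordinates leave finitely many choices for the remaining one.

Let $F$ be $k$-separating on $X^r$, with parameters in $D^\tau$. For $t=(t_1,\dots,t_m)\in D^{m\tau}$ put
\[
H_t=\{e\in X^r: S\cap\big(F(e,t_1)\times\dots\times F(e,t_m)\big)\neq\emptyset\}.
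\]

Let $e_1,\dots,e_j\in H_t$ be distinct, with $j\leq k$. We show $\dim(t/\bar e)\leq m\tau-j$. If no $t_l$ is generic over $\bar e$, then $\dim(t/\bar e)\leq m\tau-m$. So suppose that, say, $t_1$ is generic over $\bar e$. For each $i$ choose $(z_{i1},\dots,z_{im})\in S$ witnessing $e_i\in H_t$. By separation, $z_{11},\dots,z_{j1}$ are independent over $\bar e$. They are algebraic over $\bar et_1$, so $\dim(t_1/\bar ez_{11}\dots z_{j1})=\tau-j$. But $z_{i1}$ is algebraic over $z_{i2}\dots z_{im}$, hence over $\bar et_2\dots t_m$. Thus $\dim(t_1/\bar et_2\dots t_m)\leq\tau-j$, as required.

Now let $e\in X^r$. We may take $\bar y$ independent from $e$. Each $y_l$ is generic over $e$, so there is $t_l$ with $y_l\in F(e,t_l)$ and $\dim(t_l/ey_l)=\tau-1$. Choose each $t_l$ independent from $\bar yt_1\dots t_{l-1}$ over $ey_l$. Then $e\in H_t$ and $\dim(t/e)=(m-1)+m(\tau-1)=m\tau-1$.
\end{proof}

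In general $X$ cannot be replaced by $D$, already for $r=k=2$; see \cite[Example 3.6]{CH22}.

\subsection{Generic sections}

We first bound dimensions from above.

\begin{observation}
\label{obs: sparse}
Let $E$ be a union of finitely many sets $H^i_{t_i}$, each from a $k$-interpolating family, where the concatenation $t$ of the $t_i$ is generic over $P$. If $j\leq k$ distinct members of $E$ have all their coordinates in a finite tuple $Y$, then
\[
\dim(Y/Pt)\leq\dim(Y/P)-j.
\]
Indeed, $\dim(t/PY)\leq\sum_i\dim(t_i/Y)\leq|t|-j$, and additivity does the rest.
\end{observation}

\begin{lemma}
\label{lemma: relative sparse}
With $E$ as above, let $Z$ be a subtuple of $Y$. Assume that $j$ distinct members of $E$ have all their coordinates in $Y$, and that none of them is algebraic over $PZt$. If $j(\dim(Z/P)+1)\leq k$, then
\[
\dim(Y/PZt)\leq\dim(Y/PZ)-j.
\]
\end{lemma}

\begin{proof}
Let $m=\dim(Z/P)+1$, and let $Y^1,\dots,Y^m$ be independent conjugates of $Y$ over $PZt$. Together they contain $mj$ distinct members of $E$. Therefore
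\[
m\dim(Y/PZt)\leq\dim(Y^1\dots Y^m/Pt)\leq\dim(Z/P)+m\dim(Y/PZ)-mj.
\]
Divide by $m$ and round down.
\end{proof}

\begin{definition}
Let $x$ be a finite tuple from $X$ with a subtuple $e\in X^r$, and let $(H_t)_{t\in D^\tau}$ be a $k$-interpolating family in $X^r$, with $k\geq 2$. A \emph{$k$-section of $x$ at $e$ over $P$} is a tuple $t$ with $e\in H_t$ and $\dim(t/Px)=\tau-1$.
\end{definition}

Such sections always exist, by Proposition \ref{prop: interpolation}. The next lemma plays the role of Bertini's theorem.

\begin{lemma}
\label{lemma: Bertini}
Let $t$ be a $k$-section of $x$ at $e$ over $P$, where $e\notin\acl(P)$. Then $t$ is generic over $P$, and for every subtuple $Z$ of $x$,
\[
\dim(Z/Pt)=\begin{cases}\dim(Z/P)-1&\text{if }e\in\acl(PZ),\\ \dim(Z/P)&\text{otherwise.}\end{cases}
\]
Equivalently, $\dim(Z/Pt)=\min\{\dim(Z/P),\dim(Ze/P)-1\}$.
\end{lemma}

\begin{proof}
We have $\dim(t/PZ)\geq\tau-1$, with equality if $e\in\acl(PZ)$. Suppose equality holds although $e\notin\acl(PZ)$. Then $e\ind_{PZ}t$. Let $e'$ be a conjugate of $e$ over $PZt$, independent from $e$ over that set. Then $e'\neq e$, $e'\in H_t$, and $t\ind_{PZ}ee'$. So $\dim(t/ee')\geq\tau-1$, contradicting interpolation. Hence $t$ is generic over $PZ$ exactly when $e\notin\acl(PZ)$, and in particular over $P$. The formula follows by additivity.
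\end{proof}

The main point of this section is that a sufficiently interpolating section creates no new intersections.

\begin{prop}
\label{prop: meets}
For every $n$ there is $k$ with the following property. Let $\dim(x/P)\leq n$, and let $t$ be a $k$-section of $x$ at $e$ over $P$, where $e\notin\acl(P)$. Let $A,B$ be subtuples of $x$ that meet in $C=A\cap B$ over $P$. Assume that each $K\in\{A,B\}$ either contains $e$ or satisfies $e\notin\acl(PKt)$. Then $A,B$ meet in $C$ over $Pt$.
\end{prop}

\begin{proof}
We suppress $P$, and may assume $\dim(x)=n$. Put $N=(n+1)^2$ and $k=(N+1)(n(N+1)+1)$, which suffices for all uses of Observation \ref{obs: sparse} and Lemma \ref{lemma: relative sparse} below. If $e\subseteq C$, then $t\ind_C x$ and Observation \ref{obs: base change} applies. So assume $e\nsubseteq C$. Then $e\notin\acl(C)$, and $\dim(C/t)=\dim(C)$.

Let $x_0,\dots,x_N$ be a conjugate chain over $t$. Write $Y=x_0\dots x_N$, and let $e_i$ be the copy of $e$ in $x_i$. Let $J$ consist of $0$ and those $i\geq 1$ for which $e_i\nsubseteq K_{i-1}$. For $0\neq i\in J$ we have $e_i\notin\acl(K_{i-1}t)$, hence $e_i\notin\acl(x_0\dots x_{i-1}t)$. So the $e_i$ with $i\in J$ are distinct members of $H_t$. By Lemma \ref{lemma: Bertini}, $\dim(x_0/t)=n-1$, and for $i\geq 1$:
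\begin{itemize}
\item if $i\notin J$, then $\dim(x_i/K_{i-1}t)=\dim(x_i/K_{i-1})$;
\item if $i\in J$, then $\dim(x_i/K_{i-1}t)=\dim(x_i/K_{i-1})-1$ and $\dim(e_i/K_{i-1})=\dim(e_i/K_{i-1}t)+1\geq 2$.
\end{itemize}
Summing along the chain,
\[
\dim(Y/t)=n+\sum_{i\geq 1}\dim(x_i/K_{i-1})-|J|\geq\dim(Y)-|J|.
\]
By Observation \ref{obs: sparse}, equality holds. Hence $x_0,\dots,x_N$ is also a chain over $\emptyset$.

Let $J_0=\{i\in J:e_i\in\acl(x_0x_Nt)\}$, and let $Z$ consist of $x_0$, $x_N$ and the $e_i$ with $i\in J_0$. Lemma \ref{lemma: relative sparse} gives $\dim(Y/Zt)\leq\dim(Y/Z)-|J\setminus J_0|$. Subtracting this from $\dim(Y/t)=\dim(Y)-|J|$, we obtain
\[
\dim(x_0x_N/t)=\dim(Z/t)\geq\dim(Z)-|J_0|.\tag{$*$}
\]
Each $e_i$ with $0\neq i\in J_0$ has dimension at least two over $x_0\dots x_{i-1}$, so $\dim(Z)\geq n+2(|J_0|-1)$. As the left side of $(*)$ is at most $2n-2$, we get $|J_0|\leq n$. By the choice of $N$ there are $p\geq 0$ and $q=p+n+1\leq N$ such that $J_0$ misses the interval $(p,q]$.

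Let $Z^-$ consist of $x_0$ and the $e_i$ with $i\in J_0$, $i\leq p$. Let $Z^+$ consist of $x_N$ and the $e_i$ with $i\in J_0$, $i>q$. Let $j^-$ and $j^+$ count these indices. By Lemma \ref{lemma: chains}(1), $Z^-\ind_C Z^+$. By Observation \ref{obs: sparse}, $\dim(Z^\pm)-j^\pm\geq\dim(Z^\pm/t)\geq n-1$. Substituting in $(*)$,
\[
\dim(x_0x_N/t)\geq 2(n-1)-\dim(C)=2\dim(x/t)-\dim(C/t).
\]
Thus $x_0\ind_{Ct}x_N$, and Lemma \ref{lemma: chains}(2) finishes the proof.
\end{proof}

We collect what happens after several sections. For subtuples $e_1,\dots,e_m$ and $S\subseteq\{1,\dots,m\}$, write $e_S$ for the union of the $e_i$ with $i\in S$.

\begin{cor}
\label{cor: sections}
Let $x$ be a finite tuple from $X$ with subtuples $e_1,\dots,e_m$ such that $\dim(e_S/P)\geq|S|$ for all $S$. Let $t_i$ be a $k$-section of $x$ at $e_i$ over $Pt_1\dots t_{i-1}$, and let $t=t_1\dots t_m$.
\begin{enumerate}
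\item The tuple $t$ is generic over $P$, and for every subtuple $Z$ of $x$,
\[
\dim(Z/Pt)=\min_S\big(\dim(Ze_S/P)-|S|\big).
\]
\item Let $k$ be large enough in terms of $\dim(x/P)$. Let $A,B\subseteq x$ meet in $A\cap B$ over $P$, and assume that each $K\in\{A,B\}$ contains every $e_i$ that is algebraic over $PKt$. Then $A,B$ meet in $A\cap B$ over $Pt$.
\end{enumerate}
\end{cor}

\begin{proof}
By induction on $m$. The formula for $m-1$ sections and the hypothesis give $\dim(e_m/Pt_1\dots t_{m-1})\geq 1$. Apply Lemma \ref{lemma: Bertini} and Proposition \ref{prop: meets} over $Pt_1\dots t_{m-1}$.
\end{proof}

Finally, the new parameters can be moved into the named model $M$.

\begin{lemma}
\label{lemma: specialization}
Let $y$ be a finite tuple from $X$ with a subtuple $u$, and let $t$ be a finite tuple from $D$ with $t\ind u$. Then there is a tuple $y'$, agreeing with $y$ on $u$ and satisfying the same equalities between coordinates, such that for all sets of indices $Z,A,B$:
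\begin{enumerate}
\item $\dim(y'_Z)=\dim(y_Z/t)$;
\item if $y_A,y_B$ meet in $y_{A\cap B}$ over $t$, then $y'_A,y'_B$ meet in $y'_{A\cap B}$ over $\emptyset$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $n=\dim(y/t)$. Choose $\varphi(v,t)\in\tp(y/t)$ that specifies the equalities between coordinates, and whose solutions of dimension $n$ over $t$ all realize $\tp(y/t)$. Require also that $\varphi$ witness each dependence $y_i\in\acl(y_Zt)$ by a formula with finitely many solutions for all values of its other variables. Then any solution $v$ of any instance $\varphi(v,s)$ has
\[
\dim(v_Z/s)\leq\dim(y_Z/t),\qquad\dim(v/v_Zs)\leq\dim(y/y_Zt),
\]
and all these are equalities when $\dim(v/s)=n$.

For $A,B$ as in (2), let $V_s$ be the set of sequences $v_0,\dots,v_{n+1}$ of solutions of $\varphi(v,s)$ that agree alternately on $A$ and on $B$. Let $d$ be the dimension over $t$ of a conjugate chain of this length starting at $y$. By the inequalities above, $\dim(V_s)\leq d$, and the points of $V_s$ of dimension $d$ over $s$ are exactly the chains over $s$ whose terms have dimension $n$. By Lemma \ref{lemma: chains}(1), for $s=t$ every such point satisfies
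\[
\dim(v_0v_{n+1}/s)\geq 2n-\dim(y_{A\cap B}/t).
\]
By Observation \ref{obs: definability}, this is a definable condition on $s$. So is the condition that the solutions of $\varphi(v,s)$ extending $u$ form a set of dimension $\dim(y/ut)$.

These finitely many conditions are defined over $Mu$ and hold for $t$. As $t\ind u$, they hold for some $s$ in $M$. Let $y'$ be a solution of $\varphi(v,s)$ extending $u$ with $\dim(y'/u)=\dim(y/ut)$. Then $\dim(y')=n$, which gives (1). A conjugate chain starting at $y'$ is a point of $V_s$ of dimension $d$, so its ends are independent over $y'_{A\cap B}$. Lemma \ref{lemma: chains}(2) gives (2).
\end{proof}

\section{Hrushovski constructions}

\subsection{The limit of reducts}

We view a hypergraph as a structure with one predicate for each size of edge. Edges are non-empty finite sets. A finite set $A$ is \emph{self-sufficient} in a hypergraph $\mathcal N$, written $A\strong\mathcal N$, if $\delta(Y)\geq\delta(A)$ for all finite $Y\supseteq A$. For a non-empty set $I$ of positive integers, let $\mathcal C_I$ be the class of finite hypergraphs $B$ with edge sizes in $I$ and $\emptyset\strong B$. A hypergraph $\mathcal N$ whose finite induced subgraphs lie in $\mathcal C_I$ is \emph{rich} if, whenever $A\strong\mathcal N$ and $A\strong B\in\mathcal C_I$, there is an embedding of $B$ over $A$ with self-sufficient image.

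\begin{fact}[see \cite{Hru93,EF11,Mer20}]
\label{fact: rich}
If $\emptyset\strong\mathcal N$, then every finite set lies in a finite self-sufficient set, inside which its dimension $\dm$ can be computed. There is a countable rich hypergraph $\mathcal M_I$. Any two rich hypergraphs are back-and-forth equivalent, hence elementarily equivalent.
\end{fact}

\begin{definition}
Fix $I$ and $k\geq 2$. For each $r\in I$ with $r\leq k$, choose a $k$-interpolating family $H^r$ in $X^r$ and parameters $t_{r,1},\dots,t_{r,2k}$ for it, so that the concatenation $t$ of all the $t_{r,l}$ is generic. Let $R_k$ consist of the $r$-element subsets of $X$ that have an enumeration in some $H^r_{t_{r,l}}$.
\end{definition}

Using many independent parameters ensures that most of them are generic over any given small set, however special that set may be.

\begin{theorem}
\label{thm: limit}
Every non-principal ultraproduct $\mathcal N$ of the definable hypergraphs $(X,R_k)$ is rich. In particular, $\mathcal N\equiv\mathcal M_I$.
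\end{theorem}

\begin{proof}
A finite $Y\subseteq\mathcal N$ is represented by sets $Y_k\subseteq X$, and $Y_k\cong Y$ for almost all $k$. If $Y$ had more than $|Y|$ edges, Observation \ref{obs: sparse} would give $\dim(Y_k/t)<0$ for almost all $k$. So $\emptyset\strong\mathcal N$.

\medskip
\noindent\textbf{Claim 1.} If $A\strong\mathcal N$, then there is $w\notin A$ such that $A\cup\{w\}\strong\mathcal N$ and $w$ lies in no edge contained in $A\cup\{w\}$.

\begin{proof}[Proof of claim]
Choose $w_k\in X\setminus\acl(A_kt)$, and let $w$ be the resulting point of $\mathcal N$. It is enough to show that $\delta(Y)>\delta(A)$ for every finite $Y\supseteq A\cup\{w\}$. There is $Z$ with $A\subseteq Z\subseteq Y\setminus\{w\}$ such that $Z_k=Y_k\cap\acl(A_kt)$ for almost all $k$. Apply Lemma \ref{lemma: relative sparse} to the edges of $Y_k$ not contained in $Z_k$. For almost all $k$ we get
\[
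1\leq\dim(Y_k/Z_kt)\leq\delta(Y)-\delta(Z)\leq\delta(Y)-\delta(A).\qedhere
\]
\end{proof}

\noindent\textbf{Claim 2.} If $A\subseteq\mathcal N$ and $A\strong B\in\mathcal C_I$, then there is an injection $B\to\mathcal N$ that fixes $A$ and takes edges to edges.

\begin{proof}[Proof of claim]
It suffices to find such an injection into $(X,R_k)$ over $A_k$ whenever $k\geq|B|$ and $A_k\cong A$. Extend $A_k$ to a tuple $x$ indexed by $B$, using points independent over $A_k$. Let $e_1,\dots,e_m$ be the subtuples enumerating the edges of $B$ not contained in $A$, so $m\leq k$. Since $A\strong B$, we have $\dim(e_S/A_k)\geq|S|$ for all $S$. By Corollary \ref{cor: sections}(1) there is a tuple $s_1\dots s_m$, generic over $A_k$, with $e_i\in H^{|e_i|}_{s_i}$.

Order the $t_{r,l}$ linearly. As $\dim(A_k)\leq k$, all but at most $k$ of them are generic over $A_k$ and their predecessors. So we can choose distinct parameters $t_{|e_i|,l_i}$, for $i\leq m$, that together are generic over $A_k$. An automorphism over $A_k$ takes $s_1\dots s_m$ to them, and the image of $x$ is the required injection.
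\end{proof}

Now let $A\strong\mathcal N$ and $A\strong B\in\mathcal C_I$. Let $A'$ be the union of $A$ and a basis of $B$ over $A$ with respect to $\dm$. Then $A'\strong B$, the only edges of $A'$ are those of $A$, and $\delta(A')=\delta(B)$. By Claim 1 we may assume $A'\strong\mathcal N$. Let $f$ be given by Claim 2 for $A'\strong B$. Then
\[
\delta(A')\leq\delta(f[B])\leq\delta(B)=\delta(A').
\]
So $f[B]$ has no additional edges, and is self-sufficient.
\end{proof}

In $\mathcal M_{\{3\}}$ every pair of points lies in an edge. Hence the next proposition shows that no locally modular set has $\mathcal M_{\{3\}}$ as such a limit.

\begin{prop}
\label{prop: converse}
Let $D$ be locally modular, and let $R$ be a definable hypergraph on a strongly minimal set in $D^{\eq}$, with edges of size three. If every pair lies in an edge, then $\delta(Y)<0$ for some $Y$ with $|Y|\leq 45$.
\end{prop}

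\begin{proof}
Name a model over which everything is defined. Take an edge $\{x,y,z\}$ with $x,z$ independent. If $y\notin\acl(xz)$, then six independent points carry twenty edges. If $y\in\acl(x)$, take four independent copies $x_iy_i$ of $xy$ and four further independent points $z_j$. The sets $\{x_i,y_i,z_j\}$ are sixteen edges on at most twelve points. The case $y\in\acl(z)$ is symmetric.

Otherwise $x,y,z$ are dependent and pairwise independent. Let $x'z'$ be an independent copy of $xz$ over $y$. Any three of $x,x',z,z'$ are independent, so none of them lies in $W=\acl(xx')\cap\acl(zz')$. By local modularity, $xx'\ind_W zz'$. Take five realizations $x_ix_i'$ of $\tp(xx'/W)$ and five realizations $z_jz_j'$ of $\tp(zz'/W)$, all independent over $W$. By stationarity, each $x_ix_i'z_jz_j'$ is conjugate to $xx'zz'$. So there is a copy $y_{ij}\in\acl(x_iz_j)$ of $y$ such that $\{x_i,y_{ij},z_j\}$ and $\{x_i',y_{ij},z_j'\}$ are edges. By independence, the twenty points $x_i,x_i',z_j,z_j'$ are distinct and no $y_{ij}$ is among them. We have found fifty edges on at most $45$ points.
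\end{proof}

\subsection{Flat pregeometries}

A pregeometry is \emph{flat} if for all finite dimensional closed sets $E_1,\dots,E_m$,
\[
\dm\Big(\bigcup_iE_i\Big)\leq\sum_{\emptyset\neq s\subseteq\{1,\dots,m\}}(-1)^{|s|+1}\dm\Big(\bigcap_{i\in s}E_i\Big).
\]
For finite $P\subseteq D$, the \emph{localization} $D_P$ is the pregeometry on $D$ with dimension function $\dim(\,\cdot\,/P)$, computed in the original language.

\begin{fact}[{\cite[subsections 2.3 and 2.4]{Mer20}}]
\label{fact: flat}
A pregeometry is flat if and only if it is the pregeometry of a hypergraph $\mathcal N$ with $\emptyset\strong\mathcal N$. If $H\sqsubseteq^*G$ and $G$ is flat, then $H$ is flat.
\end{fact}

\begin{theorem}
\label{thm: flat}
There is a finite $P\subseteq D$ such that every countable flat pregeometry $G$ is isomorphic to some $H\sqsubseteq^*D_P$. Moreover, any two closed subsets of $H$ meet in their intersection over $P$, in $D^{\eq}$.
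\end{theorem}

\begin{proof}
Let $P$ be a finite set whose closure is the named model $M$. Represent $G$ by a hypergraph, and write it as the union of finite self-sufficient sets $\emptyset=A_0\subseteq A_1\subseteq\cdots$. Call an injection $f:A_i\to X$ \emph{full} if $\dim(f[Z])=\dm(Z)$ for all $Z\subseteq A_i$, and the images of any two closed subsets of $A_i$ meet in their intersection. We show that a full $f$ on $A_i$ extends to a full map on $A_{i+1}$.

Let $u=f[A_i]$, and extend $u$ to a tuple $x$ indexed by $A_{i+1}$, using points independent over $u$. We identify subsets of $A_{i+1}$ with subtuples of $x$. Thus
\[
\dim(W)=\dm(W\cap A_i)+|W\setminus A_i|.
\]
By Observation \ref{obs: base change}(2), any two subtuples that are relatively algebraically closed in $x$ meet in their intersection.

Let $e_1,\dots,e_m$ enumerate the edges of $A_{i+1}$ not contained in $A_i$. By self-sufficiency, $\dim(e_S)\geq\dim(e_S/u)\geq|S|$ for all $S$. Take successive $k$-sections of $x$ at $e_1,\dots,e_m$, with $k$ large, and let $t$ be their concatenation. They are sections both over $\emptyset$ and over $u$. Corollary \ref{cor: sections}(1), applied over $u$ and then over $\emptyset$, gives $t\ind u$ and
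\[
\dim(Z/t)=\min_S\big(\dim(Ze_S)-|S|\big).
\]

We check that this minimum is $\dm(Z)$. Given $Z\subseteq W\subseteq A_{i+1}$, let $S$ index the $e_j$ contained in $W$. Then $\dim(Ze_S)-|S|\leq\dim(W)-|S|\leq\delta(W)$. Conversely, given $S$, obtain $W$ from $Z\cup e_S$ by enlarging its part in $A_i$ to a subset of $A_i$ with the least possible $\delta$. Then $\delta(W)\leq\dim(Ze_S)-|S|$.

A closed subset of $A_{i+1}$ is therefore relatively algebraically closed in $x$ over $t$, hence also over $\emptyset$. By Corollary \ref{cor: sections}(2), any two such sets meet in their intersection over $t$. Lemma \ref{lemma: specialization} now yields a full map on $A_{i+1}$ extending $f$.

Take the union of these maps, and replace each point by one of its preimages under $\pi$. This embeds $G$ in $D_P$. A closed subset of $G$ intersects each $A_i$ in a closed subset of $A_i$, so the statement about meets passes to the union.
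\end{proof}

\begin{cor}
\label{cor: unavoidable}
A countable pregeometry is $\sqsubseteq^*$-embedded in a localization of every non-locally modular strongly minimal set if and only if it is flat. A finite pregeometry is embedded in a localization of every such set if and only if it is a gammoid, that is, a restriction of a finite flat pregeometry.
\end{cor}

\begin{proof}
One direction of each statement is Theorem \ref{thm: flat}. For the other, the strongly minimal set of \cite{Hru93} is flat and not locally modular. Its localizations are flat, since localizing lowers both sides of the defining inequality by the same amount. Apply Facts \ref{fact: flat} and \ref{fact: rich}.
\end{proof}

We can now state the dichotomy in full.

\begin{cor}
\label{cor: dichotomy}
For any sufficiently saturated strongly minimal set $D$, the following are equivalent:
\begin{enumerate}
\item $D$ is not locally modular.
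\item Hrushovski's construction $\mathcal M_{\{3\}}$ is elementarily equivalent to an ultraproduct of definable hypergraphs on a definable finite-to-one image of $D$.
\item The generic flat pregeometry $\mathcal G$ is $\sqsubseteq^*$-embedded in a localization of $D$.
\end{enumerate}
\end{cor}

\begin{proof}
By Theorems \ref{thm: limit} and \ref{thm: flat}, (1) implies (2) and (3). By Proposition \ref{prop: converse} and \L o\'s's theorem, (2) implies (1). Assume (3). In the generic hypergraph, take a self-sufficient set consisting of an edge $\{x,x',z,z'\}$ and an isolated point $p$. The closures of $pxx'$ and $pzz'$ have dimension three, span dimension four, and intersect in the closure of $p$. The same then holds in the localization of $D$. So the modular law fails for two closed sets sharing a non-algebraic point, which is (1).
\end{proof}

\subsection{Fusion}

To compare arbitrary strongly minimal sets we use finite pieces of their lattices of closed sets.

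\begin{definition}
A \emph{configuration} is a finite pregeometry $K$ with a set $\Pi$ of pairs of closed subsets. A tuple $x$ indexed by $K$ in a strongly minimal set \emph{realizes} it over a set $P$ of real parameters if $\dim(x_Z/P)=\dm_K(Z)$ for all $Z\subseteq K$, and $x_A,x_B$ meet in $x_{A\cap B}$ over $P$ for all $(A,B)\in\Pi$. Write $D_1\preccurlyeq D_2$ if every configuration realized in $D_1$, over some set, is realized in $D_2$, over some set.
\end{definition}

By Observation \ref{obs: base change}, $P$ may be enlarged by any set independent from $x$ over $P$. So we may take $P$ to be a model, and then, by Fact \ref{fact: basics}(1), meets can be checked on real elements. Below, a subscript $i$ on $\dim$ or $\acl$ refers to the structure $D_i$.

\begin{lemma}
\label{lemma: reduct}
If $D_0$ is a strongly minimal expansion of $D_1$, then $D_1\preccurlyeq D_0$.
\end{lemma}

\begin{proof}
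Let $x$ realize a configuration in $D_1$. We may assume that it does so over a model of $D_0$, which we suppress. Moving $x$ by an automorphism of $D_1$, we may assume that a $D_1$-basis of $x$ is generic in $D_0$. Since $\dim_0\leq\dim_1$ over every set, the two dimensions agree on all subtuples of any tuple on which they agree. In particular they agree on subtuples of $x$.

For $(A,B)\in\Pi$, take a conjugate chain $x_0,\dots,x_N$ in $D_0$ with $N>\dim_0(x)$. Its $D_1$-dimension is at most $\dim_1(x_0)+\sum_i\dim_1(x_i/K_{i-1})$, and this sum is its $D_0$-dimension. So the two dimensions agree on it, and it is a chain in $D_1$. By Lemma \ref{lemma: chains}(1) its ends are independent over $x_{A\cap B}$ in $D_1$, hence in $D_0$. Apply Lemma \ref{lemma: chains}(2).
\end{proof}

\begin{definition}
A strongly minimal structure $D_0$ is a \emph{fusion} of its reducts $D_1$ and $D_2$ if the following holds over every small model $M_0\prec D_0$. For finite $W\subseteq D_0\setminus M_0$ put
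\[
\delta(W)=\dim_1(W/M_0)+\dim_2(W/M_0)-|W|.
\]
Then $\dim_0(Z/M_0)=\min_{W\supseteq Z}\delta(W)$ for every finite $Z\subseteq D_0\setminus M_0$.
\end{definition}

The structures of \cite{Hru92}, which exist for any two countable strongly minimal theories with the definable multiplicity property, are fusions in this sense, for every choice of the collapsing function; see also \cite{BMPZ07}. We use nothing else about them.

\begin{theorem}
\label{thm: fusion}
Let $D_0$ be a fusion of $D_1$ and $D_2$, and let $D$ be any non-locally modular strongly minimal set. Then $D_0\preccurlyeq D$ if and only if $D_1\preccurlyeq D$ and $D_2\preccurlyeq D$.
\end{theorem}

\begin{proof}
Left to right is Lemma \ref{lemma: reduct}. For the converse, let $x$ realize $(K,\Pi)$ in $D_0$ over a model $M_0$, which we suppress. Points of $K$ of dimension zero can be realized by constants, so we may assume that $x$ avoids $M_0$. Choose a finite $W\supseteq x$ with $\delta(W)=\dim_0(x)$. Then $\delta(U\cup W)\geq\delta(W)$ for all $U$, so by submodularity $\delta(U\cap W)\leq\delta(U)$. Hence
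\[
\dim_0(Z)=\min_{Z\subseteq S\subseteq W}\delta(S)\qquad\text{for all }Z\subseteq W.
\]
For $A$ closed in $K$, put $A'=W\cap\acl_0(x_A)$.

\medskip
\noindent\textbf{Claim.} If $(A,B)\in\Pi$ and $C=A\cap B$, then $A'\cap B'=C'$, and $A',B'$ meet in $C'$ both in $D_1$ and in $D_2$.

\begin{proof}[Proof of claim]
The first statement holds because $x_A,x_B$ meet in $x_C$. Let $i\in\{1,2\}$, and let $z\notin M_0$ be a real element of $\acl_i(A')\cap\acl_i(B')$. Then $z\in\acl_0(x_C)$. Choose $U\supseteq C'\cup\{z\}$ with $\delta(U)=\dim_0(C')$. Then $U\subseteq\acl_0(x_C)$, so $U\cap W=C'$. Moreover,
\[
\delta(U\cup W)+\delta(C')\geq\delta(W)+\dim_0(C')=\delta(W)+\delta(U).
\]
So the submodular inequality for $U$ and $W$ is an equality for both $\dim_1$ and $\dim_2$. That is, $U$ and $W$ are independent over $C'$ in $D_i$. As $z\in U\cap\acl_i(W)$, we get $z\in\acl_i(C')$.
\end{proof}

Thus, for $i=1,2$, the set $W$ with the dimension $\dim_i$ and the pairs $(A',B')$ is a configuration realized in $D_i$. By assumption it is realized in $D$, by a tuple $y^i$. We may arrange that both are realized over one set $P\supseteq M$, with $y^1\ind_P y^2$, and we replace them by their images in $X$. For $Z\subseteq W$ write $y_Z=y^1_Zy^2_Z$. By Observation \ref{obs: base change}(2), $y_{A'}$ and $y_{B'}$ meet in $y_{C'}$ over $P$.

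For $w\in W$ let $e_w=(y^1_w,y^2_w)$. Then $\dim(e_S/P)=\delta(S)+|S|\geq|S|$ for all $S\subseteq W$. Take successive $k$-sections of $y_W$ at the $e_w$ over $P$, with $k$ large, and let $t$ be their concatenation. By Corollary \ref{cor: sections}(1), for $Z\subseteq W$,
\begin{align*}
\dim(y_Z/Pt)&=\min_S\big(\dim_1(Z\cup S)+\dim_2(Z\cup S)-|S|\big)=\dim_0(Z),\\
\dim(y^1_Z/Pt)&=\min_S\big(\dim_1(Z\cup S)+\dim_2(S)-|S|\big)\geq\min_S\delta(Z\cup S)=\dim_0(Z).
\end{align*}
So over $Pt$ the tuples $y^1_Z$ and $y_Z$ are interalgebraic, of dimension $\dim_0(Z)$. In particular, $e_w$ is algebraic over $Py_{A'}t$ only if $w\in A'$, and likewise for $B'$. By Corollary \ref{cor: sections}(2), $y_{A'}$ and $y_{B'}$ meet in $y_{C'}$ over $Pt$. As $A'$ is interalgebraic with $x_A$ in $D_0$ for every closed $A$, the coordinates of $y^1$ indexed by $x$ realize $(K,\Pi)$ over $Pt$, and so do their preimages in $D$.
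\end{proof}

We conclude with the position of the two constructions in the order $\preccurlyeq$.

\begin{cor}
\leavevmode
\begin{enumerate}
\item If $D_1$ is flat and $D$ is not locally modular, then $D_1\preccurlyeq D$.
\item Any two non-locally modular fusions of $D_1$ and $D_2$ realize the same configurations.
\item If $D_2$ is not locally modular and $D_1\preccurlyeq D_2$, then every fusion of $D_1$ and $D_2$ realizes exactly the configurations of $D_2$. In particular, a fusion of two algebraically closed fields of characteristic $p\geq 0$ realizes exactly the configurations of one such field.
\end{enumerate}
\end{cor}

\begin{proof}
(1) Let $x$ realize a configuration in $D_1$ over $Q$. Choose a finite $Q_0\subseteq Q$ with $x\ind_{Q_0}Q$, so that $x$ realizes it over $Q_0$. In a hypergraph representing $D_1$, take a finite self-sufficient set containing $xQ_0$. Its pregeometry is flat, so it embeds in $D_P$ as in Theorem \ref{thm: flat}. The image of $x$ realizes the configuration over $P$ and the image of $Q_0$.

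(2) and (3) follow from Lemma \ref{lemma: reduct} and Theorem \ref{thm: fusion}.
\end{proof}

\end{document}
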